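\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\diam}{diam}
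\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Two weight inequalities without bumps]{On Two Weight Inequalities without Bumps for Calder\'on--Zygmund Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ and $w$ be locally finite measures on $\R^d$, and let $1<p<\infty$. We show that the two weight $A_p$ condition, with no bump and no testing condition, implies
\[
\|T(f\sigma)\|_{L^{p,\infty}(w)}\lesssim \|f\|_{L^{p,1}(\sigma)}
\]
for all Calder\'on--Zygmund operators $T$. For the Riesz transforms, and measures with no common atom, the condition is also necessary. This answers a question of Sawyer and Uriarte-Tuero. The Muckenhoupt--Wheeden conjectures, which are false in $L^p$, are shown to hold from $L^{p,r}(\sigma)$ to $L^{p,s}(w)$ for all $r<p<s$, with sharp constants as $r,s\to p$. Finally, we characterize the closed sets $E$ such that the $A_p$ condition with tails controls the $L^p$ norm for all $\sigma$ supported on $E$. In particular, this determines the sets on which Sarason's conjecture holds.
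\end{abstract}

\maketitle

\section{Introduction}

This paper is about two weight inequalities for singular integrals. A \emph{weight} is any locally finite positive Borel measure on $\R^d$; it need not have a density. Given weights $\sigma,w$ and $1<p<\infty$, one would like to decide whether
\begin{equation}\label{e:T}
\|T(f\sigma)\|_{L^p(w)}\lesssim\|f\|_{L^p(\sigma)}
\end{equation}
for a Calder\'on--Zygmund operator $T$, by looking only at the size of the weights. Write $\av\sigma_Q=\sigma(Q)/|Q|$. The first candidate is the two weight $A_p$ condition
\begin{equation}\label{e:Ap}
[\sigma,w]_p:=\sup_{Q\text{ a cube}}\av\sigma_Q^{1/p'}\av w_Q^{1/p}<\infty .
\end{equation}
If $\sigma=w^{1-p'}$, this is the right condition \cite{HMW}. For general pairs it does not imply \eqref{e:T}. The bump conditions repair this by replacing the averages in \eqref{e:Ap} with Orlicz norms, see \cite{CRV,LaceyBump,Lerner}. We ask the complementary question: what is true if the hypothesis is left as it is?

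For the maximal function $M\mu=\sup_Q\av{|\mu|}_Q\one_Q$ the answer is classical. Put $M_\sigma f=M(f\sigma)$.

\begin{prior}[Muckenhoupt \cite{Muck}, Sawyer \cite{Saw82}]\label{t:M}
The norm of $M_\sigma:L^p(\sigma)\to L^{p,\infty}(w)$ is comparable to $[\sigma,w]_p$. The norm of $M_\sigma:L^p(\sigma)\to L^p(w)$ is comparable to
\[
\sup_Q\sigma(Q)^{-1/p}\|\one_QM(\sigma\one_Q)\|_{L^p(w)} .
\]
\end{prior}

Two well-known conjectures proposed equally simple answers for singular integrals.

\begin{conjecture}[Muckenhoupt and Wheeden]\label{c:MW}
Set
\[
\fM=\|M_\sigma:L^p(\sigma)\to L^p(w)\|,\qquad \fM^*=\|M_w:L^{p'}(w)\to L^{p'}(\sigma)\| .
\]
If $\fM$ and $\fM^*$ are finite, then \eqref{e:T} holds. If $\fM^*$ is finite, then the weak type version of \eqref{e:T} holds.
\end{conjecture}

\begin{conjecture}[Sarason]\label{c:S}
For $d=1$ and $p=2$, the Hilbert transform satisfies \eqref{e:T} if the product of the Poisson extensions of $\sigma$ and $w$ is bounded.
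\end{conjecture}

Both are false. For the first see Reguera and Thiele \cite{RT} and Reguera and Scurry \cite{RS}, and for the second see Nazarov \cite{Naz,NV}. We determine how much of each is true.

Our first theorem identifies the inequality that the $A_p$ condition characterizes for singular integrals. Here $T_\natural$ is the maximal truncation of $T$, and $L^{p,r}$ is the Lorentz space. These and the constant $C_T$ are defined in \S\ref{s:not}.

\begin{theorem}\label{t:one}
For all weights $\sigma,w$, all $1<p<\infty$ and all Calder\'on--Zygmund operators $T$,
\begin{equation}\label{e:one}
\|T_\natural(f\sigma)\|_{L^{p,\infty}(w)}\lesssim C_T\,[\sigma,w]_p\,\|f\|_{L^{p,1}(\sigma)} .
\end{equation}
Conversely, if $\sigma$ and $w$ have no common atom and the truncations of the Riesz transforms map $L^{p,1}(\sigma)$ to $L^{p,\infty}(w)$ with norm at most $N$, then $[\sigma,w]_p\lesssim N$.
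\end{theorem}

In particular, for all bounded Borel sets $E$ and $F$,
\[
\int_F T_\natural(\sigma\one_E)\,dw\lesssim C_T[\sigma,w]_2\sqrt{\sigma(E)w(F)} .
\]
Sawyer \cite{Saw19} obtained such a bound when one of the weights is in $A_\infty$. Sawyer and Uriarte-Tuero \cite{SU} asked whether the resulting \emph{bilinear indicator/cube testing} constant of the Hilbert transform is controlled by the Muckenhoupt constant, for suitable doubling weights. Theorem~\ref{t:one} says that it is, for all weights and all $T$. Neither Lorentz index in \eqref{e:one} can be improved, see \S\ref{s:ex}.

The second theorem says that $T$ inherits the bounds of $M$, up to an arbitrarily small loss in the second Lorentz index. For $1\le t\le\infty$ let
\[
\fM_{p,t}(\sigma,w):=\sup_Q\sigma(Q)^{-1/p}\|\one_QM(\sigma\one_Q)\|_{L^{p,t}(w)} .
\]

\begin{theorem}\label{t:two}
Let $1<p<\infty$ and $1\le r\le p\le s\le\infty$. Let $1\le t<s$ and $1\le u<r'$. For all weights $\sigma,w$ and all Calder\'on--Zygmund operators $T$,
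\[
\|T_\natural(f\sigma)\|_{L^{p,s}(w)}\lesssim C_T\Bigl\{\frac{\fM_{p,t}(\sigma,w)}{1-t/s}+\frac{\fM_{p',u}(w,\sigma)}{1-u/r'}\Bigr\}\|f\|_{L^{p,r}(\sigma)} .
\]
If $s=\infty$, the first term in braces may be omitted.
\end{theorem}

The case $r=s=p$ gives \eqref{e:T} itself, as soon as the two testing conditions for $M$ hold with some $t<p$ and $u<p'$. The case $t=p$, $u=p'$ gives the Muckenhoupt--Wheeden conjectures off the diagonal of the Lorentz scale.

\begin{corollary}\label{c:two}
For $1\le r<p<s\le\infty$,
\begin{align*}
\|T_\natural(f\sigma)\|_{L^{p,s}(w)}&\lesssim C_T\Bigl\{\frac{\fM}{1-p/s}+\frac{\fM^*}{1-p'/r'}\Bigr\}\|f\|_{L^{p,r}(\sigma)},\\
\|T_\natural(f\sigma)\|_{L^{p,\infty}(w)}&\lesssim C_T\,\frac{\fM^*}{1-p'/r'}\,\|f\|_{L^{p,r}(\sigma)} .
\end{align*}
For the Hilbert transform, the supremum of the $L^{p,r}(\sigma)\to L^{p,s}(w)$ norm over pairs with $\fM+\fM^*\le1$ is comparable to $(1-p/s)^{-1}+(1-p'/r')^{-1}$. It is infinite if $r=p$ or $s=p$.
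\end{corollary}

Our third theorem returns to $L^p$, and to Conjecture~\ref{c:S}. The $A_p$ characteristic \emph{with tails} is
\begin{equation}\label{e:tails}
\cA_p(\sigma,w):=\sup_Q\sigma(Q)^{\frac1{p'}}\Bigl[\sum_{i\ge0}\frac{w(2^iQ)}{|2^iQ|^p}\Bigr]^{\frac1p}+\sup_Qw(Q)^{\frac1p}\Bigl[\sum_{i\ge0}\frac{\sigma(2^iQ)}{|2^iQ|^{p'}}\Bigr]^{\frac1{p'}} .
\end{equation}
For $d=1$ and $p=2$ it is equivalent to Sarason's condition, see Remark~\ref{r:poisson}. Whether it controls the $L^p$ norm depends on how much of a Cantor set fits inside the support of $\sigma$.

\begin{definition}\label{d:depth}
Every nonempty subset of $\R^d$ has \emph{depth} at least $0$. A set has depth at least $n+1$ if it contains sets $A,B$, each of depth at least $n$, with
\[
\dist(A,B)>0,\qquad \max\{\diam A,\diam B\}\le\tfrac12\dist(A,B).
\]
We write $\dep E$ for the supremum of the $n$ such that $E$ has depth at least $n$, and put $\dep\emptyset=-1$.
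\end{definition}

\begin{theorem}\label{t:three}
Let $E\subset\R^d$ be closed and nonempty, and let $1<p<\infty$. If $\supp\sigma\subset E$ and $w$ is any weight, then for all Calder\'on--Zygmund operators $T$,
\[
\|T_\natural(f\sigma)\|_{L^p(w)}\lesssim C_T\,(1+\dep E)^{\max\{1/p,\,1/p'\}}\,\cA_p(\sigma,w)\,\|f\|_{L^p(\sigma)} .
\]
For every $E$ the factor $(1+\dep E)^{\max\{1/p,1/p'\}}$ is sharp for the Riesz transforms, up to a constant depending on $d$ and $p$. In particular, $\cA_p$ controls their norms uniformly over such pairs if and only if $E$ has finite depth.
\end{theorem}

A set of $N$ points has depth at most $\log_2N$, and this is attained when $N$ is a power of $2$. So if $\sigma$ has $N$ atoms, Sarason's conjecture fails by at most $\sqrt{\log N}$, and in the worst case by that much. For sequences of exponential growth, an $A_2$ type criterion was found by Belov, Mengestie and Seip \cite{BMS}, even in the complex plane. On the line, Theorem~\ref{t:three} shows exactly how far the sparseness of the support can be relaxed. Depth is a metric relative of Bateman's splitting number \cite{Bateman} and of the order of a lacunary set \cite{SS}.

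\medskip

We add some context. Cruz-Uribe, Martell and P\'erez \cite{CMP} proved Conjecture~\ref{c:MW} from $L^p$ to $L^q$ for $p<q$. In Corollary~\ref{c:two} the two principal exponents are equal. Conjecture~\ref{c:MW} and P\'erez's theorem \cite{Perez} led to the separated bump conjecture \cite{CRV}. Lacey \cite{LaceyBump} proved that conjecture with an extra penalty on the bumps, and Zhou \cite{Zhou} has recently proved it in $L^2$. Bump hypotheses are stronger than ours and require densities; we make no claim here about the separated bump conjecture in $L^p$ itself. In another direction, \eqref{e:T} has been characterized by testing the operator, for the Hilbert transform in \cite{LSSU,LaceyII} and for the Riesz transforms in \cite{LSSW}. None of our hypotheses involves $T$.

The proofs are short. Sorting a sparse collection by the size of $\av\sigma_Q$, and using the exponential decay of the overlap within each class, is a familiar device \cite{LPR,DLR}. Our observation is that this writes the sparse operator as a series of functions, each bounded by the maximal function, whose \emph{weak type} norms decay geometrically under the $A_p$ condition alone.

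Definitions are in \S\ref{s:not}, and \S\ref{s:gen} reduces everything to testing inequalities. Theorems~\ref{t:one} and \ref{t:two} are proved in \S\ref{s:proof}, and Theorem~\ref{t:three} in \S\ref{s:depth}. The examples for Theorem~\ref{t:one} and Corollary~\ref{c:two} are in \S\ref{s:ex}.

\section{Notation, Background}\label{s:not}

Implied constants depend only on $d$, $p$ and the H\"older exponent of the kernel. In particular they do not depend on second Lorentz indices. Cubes are half-open with sides parallel to the axes, $\ell(Q)$ is the side length, and $\lambda Q$ is the concentric dilate. We write $\av f^\sigma_Q=\sigma(Q)^{-1}\int_Qf\,d\sigma$.

A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(dx)$, given away from the support of the function by a kernel $K$ such that, for some $0<\gamma\le 1$,
\[
|K(x,y)|\le\frac{C_K}{|x-y|^d},\qquad |K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\frac{C_K|x-x'|^\gamma}{|x-y|^{d+\gamma}}
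\]
whenever $2|x-x'|<|x-y|$. Put $C_T=C_K+\|T\|_{L^2\to L^2}$. Fix a smooth nondecreasing $\chi$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For a finite, compactly supported signed measure $\mu$, set
\[
T_\varepsilon\mu(x)=\int K(x,y)\chi(|x-y|/\varepsilon)\,d\mu(y),\qquad T_\natural\mu=\sup_{\varepsilon>0}|T_\varepsilon\mu| .
\]
Norm inequalities are stated for bounded $f$ with compact support. The two weight norm of $T$ means the supremum of the norms of the $T_\varepsilon$. The Riesz transform $R_j$ has kernel $(x_j-y_j)/|x-y|^{d+1}$. For $d=1$ it is the Hilbert transform $H$.

For $1\le s\le\infty$, let
\[
\|h\|_{L^{p,s}(w)}=\bigl\|\lambda\,w(|h|>\lambda)^{1/p}\bigr\|_{L^s((0,\infty),\,d\lambda/\lambda)} .
\]
The following facts are standard \cite{BS}. This quantity is equivalent to a norm, and $L^{p,s}$ increases with $s$. It is comparable to the supremum of $\int|h|g\,dw$ over $\|g\|_{L^{p',s'}(w)}\le1$. For any dyadic grid, the maximal function $M^wg=\sup_Q\av{|g|}^w_Q\one_Q$ is bounded on $L^{p,s}(w)$, by interpolation. We also use
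\begin{gather}
\|h\|_{L^{p,s}}\le\|h\|_{L^{p,t}}^{t/s}\,\|h\|_{L^{p,\infty}}^{1-t/s},\qquad t<s,\label{e:interp}\\
\sum_i\|h_i\|_{L^{p,r}}^p\le\Bigl\|\sum_ih_i\Bigr\|_{L^{p,r}}^p,\qquad r\le p,\quad h_i\text{ disjointly supported}.\label{e:lower}
\end{gather}
The first is immediate. The second is the reverse Minkowski inequality in $L^{r/p}(d\lambda/\lambda)$, since the distribution functions of the $h_i$ add.

\begin{remark}\label{r:poisson}
Let $d=1$, and for an interval $I$ put $\alpha_i=\sigma(2^iI)/|2^iI|^2$ and $\beta_i=w(2^iI)/|2^iI|^2$. The Poisson extensions of $\sigma$ and $w$ at the point above the center of $I$, at height $|I|$, are comparable to $|I|\sum\alpha_i$ and $|I|\sum\beta_i$. Now
\[
\sum_i\alpha_i\sum_j\beta_j\le\sum_i\alpha_i\sum_{j\ge i}\beta_j+\sum_j\beta_j\sum_{i\ge j}\alpha_i\le2\cA_2(\sigma,w)^2\sum_i|2^iI|^{-2}.
\]
So the supremum of the product of the extensions is $\lesssim\cA_2(\sigma,w)^2$. The reverse inequality is obvious.
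\end{remark}

\section{General Considerations}\label{s:gen}

We call $\cQ$ \emph{sparse} if it is a finite collection of cubes from one dyadic grid, and for each $Q\in\cQ$ the members of $\cQ$ strictly inside $Q$ cover at most half of its measure. The only deep result that we need is sparse domination. It is due to Lerner \cite{Lerner}; for this pointwise form see \cite{LaceyA2,HRT}. (Our $T_\natural$ is dominated by the maximal truncation with sharp cutoffs.)

\begin{prior}\label{t:sparse}
For compactly supported $f\in L^1(dx)$ there are $3^d$ collections $\mathcal S_i$ of cubes such that
\[
T_\natural f\lesssim C_T\sum_i\sum_{Q\in\mathcal S_i}\av{|f|}_Q\one_Q\qquad\text{a.e.}
\]
For each $i$, the cubes $Q\in\mathcal S_i$ contain pairwise disjoint sets $E_Q$ with $|E_Q|\gtrsim|Q|$.
\end{prior}

We need a version for measures.

\begin{lemma}\label{l:reduce}
For finite, compactly supported measures $\mu$ (signed) and $\nu\ge0$,
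\[
\int T_\natural\mu\,d\nu\lesssim C_T\sup_{\cQ\text{ sparse}}\ \sum_{Q\in\cQ}\av{|\mu|}_Q\av\nu_Q|Q| .
\]
\end{lemma}

\begin{proof}
Put $a_Q=\av{|\mu|}_Q\av\nu_Q$ and $\mathcal M(\mu,\nu)=\sup_Qa_Q\one_Q$. Let $\mu_\delta,\nu_\delta$ be the mollifications of $\mu,\nu$ at scale $\delta$. If $\widetilde Q$ is concentric with $Q$, of side $3\max\{\ell(Q),\delta\}$, then $\av{|\mu_\delta|}_Q\lesssim\av{|\mu|}_{\widetilde Q}$, and likewise for $\nu$. So Theorem~\ref{t:sparse} gives
\[
\int T_\natural\mu_\delta\cdot\nu_\delta\,dx\lesssim C_T\int\mathcal M(\mu_\delta,\nu_\delta)\,dx\lesssim C_T\int\mathcal M(\mu,\nu)\,dx .
\]
The kernel of $T_\varepsilon$ is continuous, so $T_\varepsilon\mu_\delta\to T_\varepsilon\mu$ locally uniformly. Restrict $\varepsilon$ to a finite set, let $\delta\to0$, and then enlarge the finite set. We get $\int T_\natural\mu\,d\nu\lesssim C_T\int\mathcal M(\mu,\nu)\,dx$.

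Each cube lies in a cube of comparable size from one of $3^d$ dyadic grids. By monotone convergence, it is therefore enough to bound $\int\max_{Q\in\mathcal C}a_Q\one_Q\,dx$, where $\mathcal C$ is a finite subset of one grid and $a_Q>0$ on $\mathcal C$. Put the maximal cubes of $\mathcal C$ in $\cQ$. Inside each $Q\in\cQ$, add the maximal $Q'\in\mathcal C$ with $a_{Q'}>16a_Q$, and repeat. By Cauchy--Schwarz,
\[
\sum_{Q'}|Q'|\le(16a_Q)^{-1/2}\sum_{Q'}\bigl(|\mu|(Q')\,\nu(Q')\bigr)^{1/2}\le\tfrac14|Q| .
\]
So $\cQ$ is sparse, and $\max_{\mathcal C}a_Q\one_Q\le16\sum_{\cQ}a_Q\one_Q$.
\end{proof}

By duality, our upper bounds all follow from bounds, uniform over sparse $\cQ$, for
\[
\Lambda(f,g)=\sum_{Q\in\cQ}\av f^\sigma_Q\,\av g^w_Q\,\av\sigma_Q\,w(Q),\qquad f,g\ge0 .
\]
We may and do assume $\sigma(Q)w(Q)>0$ for all $Q\in\cQ$. For $R\in\cQ$ put
\[
S_R\sigma=\sum_{Q\in\cQ,\ Q\subset R}\av\sigma_Q\one_Q .
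\]
The next lemma is a Lorentz space form of Sawyer's testing theorem \cite{Saw88,LSUpos}. The proof is the parallel stopping argument of \cite{LSSU}, as presented in \cite{Hyt}, with \eqref{e:lower} as the one extra ingredient.

\begin{lemma}\label{l:test}
Let $1\le r\le p\le s\le\infty$. Suppose that for all $R\in\cQ$,
\[
\|S_R\sigma\|_{L^{p,s}(w)}\le N\sigma(R)^{1/p},\qquad\|S_Rw\|_{L^{p',r'}(\sigma)}\le N^*w(R)^{1/p'} .
\]
Then $\Lambda(f,g)\lesssim(N+N^*)\|f\|_{L^{p,r}(\sigma)}\|g\|_{L^{p',s'}(w)}$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ contain the maximal cubes of $\cQ$ and, inside each $F\in\mathcal F$, the maximal $Q\in\cQ$ with $\av f^\sigma_Q>2\av f^\sigma_F$. Let $E(F)$ be $F$ with these children removed. The sets $E(F)$ are disjoint and $\sigma(E(F))\ge\frac12\sigma(F)$. Hence
\begin{equation}\label{e:carl}
\sum_{F\in\mathcal F}(\av f^\sigma_F)^p\sigma(F)\le2\|M^\sigma f\|_{L^p(\sigma)}^p\lesssim\|f\|_{L^{p,r}(\sigma)}^p .
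\end{equation}
Define $\mathcal G$ and $E(G)$ in the same way from $g$ and $w$. Let $\pi_{\mathcal F}Q$ and $\pi_{\mathcal G}Q$ be the smallest cubes of $\mathcal F$ and $\mathcal G$ that contain $Q$. These two cubes are nested. By symmetry it is enough to treat the part $\Lambda'$ of the sum in which $\pi_{\mathcal G}Q\subset\pi_{\mathcal F}Q$.

For such $Q$, write $F=\pi_{\mathcal F}Q$ and $G=\pi_{\mathcal G}Q$. Then $\pi_{\mathcal F}G=F$, $\av f^\sigma_Q\le2\av f^\sigma_F$, and $\av g^w_Q\le2\av g^w_G$. Put
\[
g_F=\max_{G:\ \pi_{\mathcal F}G=F}\av g^w_G\one_G,\qquad \widetilde g_F=\sum_{G:\ \pi_{\mathcal F}G=F}\av g^w_G\one_{E(G)} .
\]
It follows that
\begin{equation}\label{e:half}
\Lambda'\le4\sum_F\av f^\sigma_F\int g_F\cdot S_F\sigma\,dw\lesssim N\sum_F\av f^\sigma_F\,\sigma(F)^{1/p}\|g_F\|_{L^{p',s'}(w)} .
\end{equation}
Since $w(G)\le2w(E(G))$, we have $w(g_F>\lambda)\le2w(\widetilde g_F>\lambda)$ for all $\lambda>0$. The functions $\widetilde g_F$ have disjoint supports, and their sum is at most $M^wg$. As $s'\le p'$, \eqref{e:lower} gives
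\[
\sum_F\|g_F\|_{L^{p',s'}(w)}^{p'}\lesssim\|M^wg\|_{L^{p',s'}(w)}^{p'}\lesssim\|g\|_{L^{p',s'}(w)}^{p'} .
\]
Apply H\"older's inequality in \eqref{e:half}, and use \eqref{e:carl}.
\end{proof}

\section{Proof of Theorems \ref{t:one} and \ref{t:two}}\label{s:proof}

On $Q$ we have $M(\sigma\one_Q)\ge\av\sigma_Q$. Thus, for all $t$ and $u$,
\begin{equation}\label{e:ApM}
[\sigma,w]_p=[w,\sigma]_{p'}\lesssim\min\{\fM_{p,t}(\sigma,w),\ \fM_{p',u}(w,\sigma)\}.
\end{equation}
Here is the main estimate.

\begin{lemma}\label{l:key}
Let $\cQ$ be sparse and $R\in\cQ$. Then
\begin{align}
\|S_R\sigma\|_{L^{p,\infty}(w)}&\lesssim[\sigma,w]_p\,\sigma(R)^{1/p},\label{e:weak}\\
\|S_R\sigma\|_{L^{p,s}(w)}&\lesssim(1-t/s)^{-1}\,\fM_{p,t}(\sigma,w)\,\sigma(R)^{1/p},\qquad1\le t<s\le\infty.\label{e:lor}
\end{align}
\end{lemma}

\begin{proof}
Write $A=[\sigma,w]_p$. For $k\in\mathbb Z$, let $\cQ_k$ consist of the $Q\in\cQ$ with $Q\subset R$ and $2^k<\av\sigma_Q\le2^{k+1}$. For $j\ge0$, let $\Omega_{k,j}$ be the set of points that lie in more than $j$ cubes of $\cQ_k$. It is a disjoint union of cubes of $\cQ_k$, namely those with exactly $j$ strict ancestors in $\cQ_k$. By sparseness,
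\[
|\Omega_{k,j}|\le2^{-j}|\Omega_{k,0}|\le2^{-j-k}\sigma(R).
\]
On $\cQ_k$ the $A_p$ condition reads $w(Q)\le A^p2^{k(1-p)}|Q|$. So the decay in $j$ passes from Lebesgue measure to $w$:
\begin{equation}\label{e:decay}
w(\Omega_{k,j})\le2^{-j}\,2^{-kp}A^p\sigma(R).
\end{equation}

We sum in $k$ first. Put $h_j=\sum_k2^k\one_{\Omega_{k,j}}$, so that $S_R\sigma\le2\sum_{j\ge0}h_j$. Since
\[
h_j\le2\max_k2^k\one_{\Omega_{k,j}}\le2\cdot\one_RM(\sigma\one_R),
\]
we have
\begin{equation}\label{e:hjt}
\|h_j\|_{L^{p,t}(w)}\le2\,\fM_{p,t}(\sigma,w)\,\sigma(R)^{1/p}.
\end{equation}
Also $\{h_j>\lambda\}$ is covered by the sets $\Omega_{k,j}$ with $2^{k+1}>\lambda$. Summing \eqref{e:decay} over these $k$,
\begin{equation}\label{e:hjw}
\|h_j\|_{L^{p,\infty}(w)}\lesssim2^{-j/p}A\,\sigma(R)^{1/p}.
\end{equation}
Now \eqref{e:weak} follows from \eqref{e:hjw} and the triangle inequality. By \eqref{e:interp}, \eqref{e:ApM}, \eqref{e:hjt} and \eqref{e:hjw},
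\[
\|h_j\|_{L^{p,s}(w)}\lesssim2^{-j(1-t/s)/p}\,\fM_{p,t}(\sigma,w)\,\sigma(R)^{1/p}.
\]
Summing this in $j$ gives \eqref{e:lor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Apply \eqref{e:lor} as stated, and again with $(\sigma,w,p,t,s)$ replaced by $(w,\sigma,p',u,r')$. These are the hypotheses of Lemma~\ref{l:test}, and Lemma~\ref{l:reduce} finishes the proof. If $s=\infty$, use \eqref{e:weak} and \eqref{e:ApM} for the first testing inequality.
\end{proof}

The upper bounds in Corollary~\ref{c:two} follow, since $\fM_{p,p}(\sigma,w)\lesssim\fM$ and $\fM_{p',p'}(w,\sigma)\lesssim\fM^*$.

\begin{proof}[Proof of Theorem~\ref{t:one}]
For \eqref{e:one}, use \eqref{e:weak} and its dual form in Lemma~\ref{l:test}, with $r=1$ and $s=\infty$.

For the converse, fix a cube $Q$. Call two dyadic subcubes $P,P'$ of $Q$ of the same generation \emph{partners} if their closures are disjoint but the closures of their parents meet. Each cube has at most $6^d$ partners. The products $P\times P'$ of partners cover $Q\times Q$ except for the diagonal, which is null for $w\times\sigma$ as there are no common atoms.

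If $P,P'$ are partners, then for some $j$ the kernel of $R_j$ has constant sign on $P\times P'$, and size $\gtrsim|P|^{-1}$. Testing a small truncation of $R_j$ on $\one_{P'}$ and $\one_P$ gives
\[
\sigma(P')w(P)\lesssim N|P|\,\sigma(P')^{1/p}w(P)^{1/p'} .
\]
Sum over the partners in generation $k$ by H\"older's inequality, and then over $k$:
\[
\sigma(Q)w(Q)\lesssim N\sum_{k\ge0}2^{-kd}|Q|\,\sigma(Q)^{1/p}w(Q)^{1/p'} .
\]
This says that $\av\sigma_Q^{1/p'}\av w_Q^{1/p}\lesssim N$.
\end{proof}

\begin{remark}
It is shown in \cite{SU} that $A_2$ does not control indicator testing for the dyadic operator $f\mapsto\sum_I\langle f,h_I\rangle|I|^{-1/2}\one_I$, where the $h_I$ are the Haar functions on $[0,1)$. This does not conflict with our argument, because that operator is unbounded on $L^2(dx)$. It sends the sum of the first $n$ Rademacher functions, which has norm $\sqrt n$, to a constant of modulus $n$.
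\end{remark}

\section{Sets of Finite Depth}\label{s:depth}

We prove Theorem~\ref{t:three}. Write $\cA=\cA_p(\sigma,w)$, and note that $[\sigma,w]_p\le\cA$. The geometric input is that a bounded set attains its full depth only near one point.

\begin{lemma}\label{l:center}
Let $X$ be bounded and nonempty, with $\dep X=n<\infty$. There is a point $c\in\overline X$ such that $\dep(X\cap Q)\le n-1$ for every cube $Q$ with $\dist(c,Q)\ge7\diam Q$.
\end{lemma}

\begin{proof}
Let $\rho$ be the infimum of the diameters of the subsets of $X$ of depth $n$. Choose such subsets $A_i$ with $\diam A_i\to\rho$, and points $c_i\in A_i$. Passing to a subsequence, $c_i\to c$. Suppose that $\dist(c,Q)\ge7\diam Q$ and $\dep(X\cap Q)=n$. Then $\diam Q\ge\rho$. So for large $i$ we have $\diam A_i\le2\diam Q$ and $|c_i-c|\le\diam Q$, whence $\dist(A_i,Q)\ge4\diam Q$. The sets $A_i$ and $X\cap Q$ then show that $\dep X\ge n+1$, a contradiction.
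\end{proof}

Assume that $n=\dep E<\infty$. Let $\cQ$ be sparse and fix $R\in\cQ$. Every cube of $\cQ$ meets $E$, as it has positive $\sigma$ measure. For $F\in\cQ$, let $c_F$ be the point given by Lemma~\ref{l:center} for $X=E\cap F$, and put
\[
\mathcal S(F)=\{Q\in\cQ:\ Q\subset F,\ \dist(c_F,Q)<7\diam Q\},\qquad\phi_F=\sum_{Q\in\mathcal S(F)}\av\sigma_Q\one_Q .
\]
Note that $F\in\mathcal S(F)$. The \emph{children} of $F$ are the maximal cubes of $\cQ$ that lie in $F$ and are not in $\mathcal S(F)$. Let $\mathcal F$ consist of $R$ and its descendants. The depth of $E\cap F$ drops from parent to child, so $\mathcal F$ has at most $n+1$ generations. Hence
\begin{equation}\label{e:layers}
\sum_{F\in\mathcal F}\mu(F)\le(n+1)\mu(R)\qquad\text{for every weight }\mu .
\end{equation}
If $Q\in\mathcal S(F)$, then every cube of $\cQ$ between $Q$ and $F$ is in $\mathcal S(F)$. So no cube of $\mathcal S(F)$ lies inside a child of $F$. It follows that $\phi_F$ is constant on each child, and that
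\begin{equation}\label{e:split}
S_F\sigma=\phi_F+\psi_F,\qquad\psi_F:=\sum_{F'\text{ child of }F}S_{F'}\sigma .
\end{equation}

The function $\phi_F$ is controlled by a Hardy type estimate. This is the only place where the tails are used.

\begin{lemma}\label{l:star}
We have $\|\phi_F\|_{L^p(w)}\lesssim\cA\,\sigma(F)^{1/p}$.
\end{lemma}

\begin{proof}
Let $B_i$ be the cube with center $c_F$ and side $16\sqrt d\,2^{-i}\ell(F)$. The cubes of $\mathcal S(F)$ of side $2^{-i}\ell(F)$ are disjoint and lie in $F\cap B_i$. So for some finite $i_*$,
\[
\phi_F\lesssim\sum_{i=0}^{i_*}\frac{\sigma(F\cap B_i)}{|B_i|}\one_{B_i}.
\]
For $m\ge0$, consider the indices $i\le i_*$ with $2^{-m-1}\sigma(F)<\sigma(F\cap B_i)\le2^{-m}\sigma(F)$. If there are any, let $i_m$ be the largest. The numbers $|B_i|^{-1}$ grow geometrically, so the terms with these indices have a sum whose $L^p(w)$ norm is
\[
\lesssim2^{-m}\sigma(F)\Bigl[\sum_{i\le i_m}\frac{w(B_i)}{|B_i|^p}\Bigr]^{1/p}\le2^{-m}\sigma(F)\,\cA\,\sigma(B_{i_m})^{-1/p'}\lesssim\cA\,\bigl(2^{-m}\sigma(F)\bigr)^{1/p}.
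\]
Sum over $m$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:three}]
We have $(\phi+\psi)^p\le\psi^p+C_p(\phi^p+\phi\psi^{p-1})$ for $\phi,\psi\ge0$. The children of $F$ are disjoint, so iterating \eqref{e:split} gives
\begin{equation}\label{e:expand}
\int(S_R\sigma)^p\,dw\lesssim\sum_{F\in\mathcal F}\Bigl[\int\phi_F^p\,dw+\int\phi_F\psi_F^{p-1}\,dw\Bigr].
\end{equation}
The cross term is handled by the weak type bound \eqref{e:weak}. By that bound and Kolmogorov's inequality, each child $F'$ satisfies
\[
\int_{F'}(S_{F'}\sigma)^{p-1}\,dw\lesssim\cA^{p-1}\sigma(F')^{1/p'}w(F')^{1/p}.
\]
Write $\phi_F(F')$ for the constant value of $\phi_F$ on $F'$. By H\"older's inequality and Lemma~\ref{l:star},
\begin{align*}
\int\phi_F\psi_F^{p-1}\,dw&\lesssim\cA^{p-1}\sum_{F'}\phi_F(F')\,w(F')^{1/p}\sigma(F')^{1/p'}\\
&\le\cA^{p-1}\|\phi_F\|_{L^p(w)}\,\sigma(F)^{1/p'}\lesssim\cA^p\sigma(F).
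\end{align*}
So \eqref{e:expand} and \eqref{e:layers} yield $\|S_R\sigma\|_{L^p(w)}\lesssim(n+1)^{1/p}\cA\,\sigma(R)^{1/p}$.

The collections $\mathcal F$ and $\mathcal S(F)$ depend only on $\cQ$, $R$ and $E$. Hence the same argument, with $(\sigma,p)$ and $(w,p')$ exchanged, gives $\|S_Rw\|_{L^{p'}(\sigma)}\lesssim(n+1)^{1/p'}\cA\,w(R)^{1/p'}$. Apply Lemma~\ref{l:test} with $r=s=p$.
\end{proof}

The lower bound adapts the Cantor set examples of \cite{LSUenergy,RS} to the geometry of $E$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:three}]
Two unit point masses, one of them on $E$, show that the best constant is $\gtrsim1$. Let $\eta=2^{-m}\le\frac14$ be small, depending only on $d$, and suppose that $\dep E\ge(2N+1)(m+1)$. We construct $\sigma$ and $w$, \emph{both} supported on $E$, with $\cA_p(\sigma,w)\lesssim1$, such that some Riesz transform has norm $\gtrsim(N+1)^{1/p}$. This is enough. Indeed the kernels are antisymmetric, so the construction for $p'$, with the weights exchanged, gives norm $\gtrsim(N+1)^{1/p'}$.

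\emph{The construction.} A bounded set of depth at least $k+1$ has a subset of depth at least $k$ with at most half its diameter. So a set of depth at least $k+m+1$ contains two sets of depth at least $k$ whose diameters are at most $\eta$ times their (positive) distance. Use this $2N+1$ times. In the odd steps, keep only one point of one of the two sets. We obtain points $x_v\in E$ and finite sets $C_v\subset E$, indexed by the binary words $v$ of length $|v|\le N$, with these properties. Put $D_v=C_v\cup\{x_v\}$ and $\rho_v=\dist(x_v,C_v)$. Then $\rho_v>0$ and $\diam C_v\le\eta\rho_v$. If $|v|=N$, then $C_v$ is one point. If $|v|<N$, then
\[
C_v=D_{v0}\cup D_{v1},\qquad\diam D_{v0},\ \diam D_{v1}\le\eta\delta_v,\qquad\delta_v:=\dist(D_{v0},D_{v1}).
\]
In particular $\rho_{v0},\rho_{v1}\le\eta\delta_v$ and $\delta_v\le\eta\rho_v$.

Let $\sigma$ be the uniform probability measure on the points $C_v$, $|v|=N$. Put $\sigma_v=\sigma(C_v)=2^{-|v|}$. Let $w$ have an atom of mass $w_v=\rho_v^{dp}\sigma_v^{1-p}$ at each $x_v$. Then $w_{v0}+w_{v1}\le\frac12w_v$, so $w(D_v)\le2w_v$. The part of $\sigma$ outside $D_v$ splits into one piece for each $1\le k\le|v|$, branching off $k$ generations above $v$, and
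\begin{equation}\label{e:pieces}
\text{the $k$th piece has mass }2^{k-1}\sigma_v\text{ and distance at least }\eta^{-k}\rho_v\text{ from }D_v .
\end{equation}

\emph{The Riesz transforms are large.} Let $\vec R=(R_1,\dots,R_d)$. For small $\eta$, the contribution of $C_v$ to $\vec R\sigma(x_v)$ has length at least $\frac12\sigma_v\rho_v^{-d}$. By \eqref{e:pieces}, the rest has length at most $\sum_{k\ge1}(2\eta^d)^k\sigma_v\rho_v^{-d}\le\frac14\sigma_v\rho_v^{-d}$. Hence
\[
\int|\vec R\sigma|^p\,dw\gtrsim\sum_v\sigma_v^p\rho_v^{-dp}w_v=\sum_v\sigma_v=N+1 .
\]
The supports of $\sigma$ and $w$ are disjoint, so small truncations have no effect.

\emph{The first half of $\cA_p$.} Let $\sigma(Q)>0$, and fix $z\in Q\cap\supp\sigma$. Let $v$ be the longest word with $Q\cap\supp\sigma\subset C_v$. As $\sigma(Q)\le\sigma_v$, we must show that
\[
\int\frac{dw(x)}{(\ell(Q)+|x-z|)^{dp}}\lesssim\sigma_v^{1-p}.
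\]
If $|v|<N$, then $Q$ meets both $D_{v0}$ and $D_{v1}$. So $\ell(Q)\gtrsim\delta_v\ge\rho_{v0},\rho_{v1}$, and the atoms in $C_v$ contribute $\lesssim\sigma_v^{1-p}$. Now let $u$ be $v$ or an ancestor of $v$. The atom $x_u$ contributes at most $w_u\rho_u^{-dp}=\sigma_u^{1-p}$. If $u$ has a sibling $u'$, then $\dist(z,D_{u'})\ge\rho_{u'}$, so $D_{u'}$ contributes at most $2\sigma_u^{1-p}$. These are all the atoms of $w$, and $\sum_u\sigma_u^{1-p}\lesssim\sigma_v^{1-p}$.

\emph{The second half of $\cA_p$.} Let $w(Q)>0$, and let $v$ be the longest word with $Q\cap\supp w\subset D_v$. If $x_v\in Q$, put $z=x_v$ and $\tau=\rho_v$. Otherwise $Q$ meets both $D_{v0}$ and $D_{v1}$; then take any $z\in Q\cap C_v$ and put $\tau=\delta_v$. In both cases $\tau\le\rho_v$, $w(Q)\lesssim\tau^{dp}\sigma_v^{1-p}$, and $\ell(Q)+|y-z|\gtrsim\tau$ for $y\in C_v$. With \eqref{e:pieces}, this gives
\[
w(Q)^{p'-1}\int\frac{d\sigma(y)}{(\ell(Q)+|y-z|)^{dp'}}\lesssim\frac{\tau^{dp'}}{\sigma_v}\cdot\frac{\sigma_v}{\tau^{dp'}}\sum_{k\ge0}(2\eta^{dp'})^k\lesssim1 .
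\]
Thus $\cA_p(\sigma,w)\lesssim1$.
\end{proof}

\section{Sharpness in the Lorentz Scale}\label{s:ex}

One family of examples shows that both Theorem~\ref{t:one} and Corollary~\ref{c:two} are optimal. It is a two parameter variant of the construction in \cite{RT,RS}.

\begin{proposition}\label{p:ex}
For all integers $L\ge3$ and $K\ge1$ there are weights $\sigma,w$ on $[0,1)$, with densities and with disjoint supports, such that $\sigma([0,1))=1$ and
\begin{gather}
\fM\lesssim1+(K/L)^{1/p},\qquad\fM^*\lesssim1,\label{e:exM}\\
\|H\sigma\|_{L^{p,s}(w)}\gtrsim K^{1/s}L^{-1/p}\log L,\qquad1\le s\le\infty.\label{e:exH}
\end{gather}
\end{proposition}

Take $L=3$ and let $K\to\infty$. By \eqref{e:ApM}, $[\sigma,w]_p\lesssim1$. So $L^{p,\infty}$ in \eqref{e:one} cannot be replaced by $L^{p,s}$ for any $s<\infty$. By duality, $L^{p,1}$ cannot be replaced by $L^{p,r}$ for any $r>1$.

Next take $K=L$. Then $\fM+\fM^*\lesssim1$, while the norm of $H$ from $L^{p,r}(\sigma)$ to $L^{p,s}(w)$ is $\gtrsim L^{1/s-1/p}\log L$ for every $r$. For $s=p$ this is unbounded. For $s>p$, the choice $L=\lceil\exp(p/(1-p/s))\rceil$ makes it $\gtrsim(1-p/s)^{-1}$. The statements about $r$ follow by duality, from the example for $p'$ with the weights exchanged. This completes the proof of Corollary~\ref{c:two}.

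\begin{proof}[Proof of Proposition~\ref{p:ex}]
Let $b=64$ and $\ell_k=(bL)^{-k}$. We define collections $\mathcal I_k$ of $L^k$ intervals of length $\ell_k$, starting from $\mathcal I_0=\{[0,1)\}$. Given $I\in\mathcal I_k$ with $k<K$, cut it into $2L$ equal slots, each of length $32\ell_{k+1}$. The children of $I$ in $\mathcal I_{k+1}$ are the intervals of length $\ell_{k+1}$ at the left ends of the first $L$ slots. Let $J_I$ be slot number $L+1$.

Let $\sigma$ be the uniform probability measure on $\bigcup\mathcal I_K$, and let
\[
w=\sum_{k=0}^{K-1}w_k,\qquad w_k=b^{k(1-p)}\sum_{I\in\mathcal I_k}\one_{J_I}.
\]
The intervals $J_I$ are pairwise disjoint. For $I\in\mathcal I_k$ and $k<K$,
\begin{equation}\label{e:basic}
\av\sigma_I=b^k,\qquad b^{kp}w(J_I)=\frac{\sigma(I)}{2L},\qquad\dist(J_I,\supp\sigma)\ge\ell_{k+1}.
\end{equation}

\emph{The Hilbert transform.} Let $x\in J_I$ with $I\in\mathcal I_k$. The children of $I$ all lie to the left of $x$, and contribute at least
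\[
2b^k\sum_{i=2}^{L+1}\frac1i\ge b^k\log L
\]
to $H\sigma(x)$. For $1\le m\le k$, consider the interval of $\mathcal I_m$ that contains $x$. Its $j$th sibling on either side has distance at least $31j\ell_m$ from $x$. So all of $\sigma$ outside $I$ contributes at most
\[
\sum_{m=1}^k\frac2{31}\,b^m(1+\log L)\le\tfrac12b^k\log L .
\]
Thus $H\sigma\ge\frac12b^k\log L$ on $\bigcup_{I\in\mathcal I_k}J_I$, a set of $w$ measure $b^{-kp}/(2L)$. These $K$ levels give \eqref{e:exH}.

\emph{The bound for $\fM$.} We check the testing condition of Theorem~\ref{t:M} on an interval $Q$. Let $x\in J_I$ with $I\in\mathcal I_k$. An interval that contains $x$ and meets $\supp\sigma$ has length at least $\ell_{k+1}$, and on such intervals the average of $\sigma$ is $\lesssim b^k$. So
\[
M(\sigma\one_Q)(x)\lesssim\min\{b^k,\ \sigma(Q)/\ell_{k+1}\}.
\]
By \eqref{e:basic}, the $J_I$ with $I\subset Q$ contribute $\lesssim(K/L)\sigma(Q)$ to $\int_QM(\sigma\one_Q)^p\,dw$. In each generation at most two other intervals $I$ meet $Q$. Writing $m_k=L^{-k-1}=b^{k+1}\ell_{k+1}$, these contribute
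\[
\lesssim\sum_k\min\{m_k,\ \sigma(Q)^pm_k^{1-p}\}\lesssim\sigma(Q).
\]

\emph{The bound for $\fM^*$.} Let $A$ be a measurable set, and let $y\in I'\cap\supp\sigma$ with $I'\in\mathcal I_{k+1}$. By \eqref{e:basic}, $M(w_k\one_A)(y)\le3\inf_{I'}M(w_k\one_A)$. Since $\av\sigma_{I'}=b^{k+1}$, the unweighted maximal theorem gives
\begin{equation}\label{e:single}
\int M(w_k\one_A)^{p'}\,d\sigma\lesssim b^k\int M(w_k\one_A)^{p'}\,dx\lesssim b^k\int_Aw_k^{p'}\,dx=w_k(A).
\end{equation}
Fix an interval $Q$. At most two of the $J_I$ meet $Q$ without lying in it, and for these we apply \eqref{e:single} with $A=Q\cap J_I$. Let $A_k$ be the union of the $J_I\subset Q$ with $I\in\mathcal I_k$, and let $n_k$ be their number. Let $k_0$ be the first index with $n_{k_0}\ge1$, if there is one. Then $Q$ meets at most $n_{k_0}+2$ intervals of $\mathcal I_{k_0}$, so $n_k\le3n_{k_0}L^{k-k_0}$ for $k\ge k_0$. Therefore $w_k(A_k)\le3b^{-p(k-k_0)}w(Q)$. By \eqref{e:single} and the triangle inequality,
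\[
\|M(w\one_Q)\|_{L^{p'}(\sigma)}\lesssim w(Q)^{1/p'}+\sum_{k\ge k_0}w_k(A_k)^{1/p'}\lesssim w(Q)^{1/p'}.
\]
Theorem~\ref{t:M} now gives \eqref{e:exM}.
\end{proof}

\end{document}
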